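\documentclass[11pt,letterpaper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[textwidth=470pt,textheight=610pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\lp}{\mathrm{LP}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}

\title{Approximability and Competitiveness\\ of Minimizing the Total Weighted Completion Time of Precedence-Constrained Jobs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jäger and Warode gave a non-clairvoyant $3$-competitive algorithm, and with it a $3$-approximation, for preemptively scheduling precedence-constrained jobs on identical parallel machines with the total weighted completion time objective. We give a polynomial-time $2.178$-approximation, which also allows release dates. It improves as well on the ratio $1+\sqrt2$ of Li for unit jobs. The ratio~$2$ known for a single machine cannot be reached: under the Small Set Expansion Hypothesis, the exact threshold for approximating the optimal value is the integrality gap of the time-indexed linear program, and this gap lies between $2.09$ and $2.178$. Finally, no non-clairvoyant algorithm, even a randomized one, is better than $3$-competitive, so the optimal competitive ratio is exactly~$3$.
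\end{abstract}

\section{Introduction}

In the problem $\mathrm P\mid\mathrm{prec},\mathrm{pmtn}\mid\sum w_jC_j$, written in the notation of~\cite{GLLK79}, partially ordered jobs must be scheduled preemptively on identical machines, and the weighted sum of their completion times is to be minimized. We study how well this can be done in polynomial time, and how well it can be done by a non-clairvoyant algorithm, which learns a processing time only when the job finishes.

On a single machine, both questions have the answer~$2$. Jäger and Warode~\cite{JW24} showed that a weighted round-robin rule is $2$-competitive. No non-clairvoyant algorithm is better~\cite{MPT94}, and no polynomial-time algorithm is better under a variant of the Unique Games Conjecture~\cite{BK09}. For parallel machines, Hall, Schulz, Shmoys, and Wein~\cite{HSSW97} gave a $3$-approximation that permits release dates. Li~\cite{Li20} obtained the ratio $1+\sqrt2\approx2.414$ for unit jobs, which carries over to preemptive scheduling in pseudopolynomial time. Simplifying an algorithm of Garg, Gupta, Kumar, and Singla~\cite{GGKS19}, Jäger and Warode gave a $3$-competitive non-clairvoyant algorithm and derived a strongly polynomial $3$-approximation from it. They asked for the exact approximability and for the best possible competitive ratio. In both cases the best lower bound was the one for a single machine.

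We first give a polynomial-time $2.178$-approximation; see Table~\ref{tab1}. Like Li, we solve the time-indexed linear program and apply list scheduling in the order of $\theta$-points. The improvement comes from the analysis. Li bounds separately the time in which a job waits for other work and the time in which it waits for a chain of predecessors. We show that if the second is long, then each piece of work that delays the job either cannot be started early or has been completed well ahead of the job in the linear program. In both cases the linear program pays more than the separate bounds account for. Our algorithm is much slower than that of~\cite{JW24}.

\begin{table}[t]
\caption{Approximation ratios on identical parallel machines}
\label{tab1}
\centering
\begin{tabular}{llc}
\toprule
&old&new\\\midrule
$\mathrm P\mid\mathrm{prec},\mathrm{pmtn}\mid\sum w_jC_j$&$3$ \cite{HSSW97,JW24}; $2.415$ (pseudopolynomial) \cite{Li20}&$2.178$\\
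$\mathrm P\mid r_j,\mathrm{prec},\mathrm{pmtn}\mid\sum w_jC_j$&$3$ \cite{HSSW97}&$2.178$\\
$\mathrm P\mid\mathrm{prec},p_j=1\mid\sum w_jC_j$&$2.415$ \cite{Li20}&$2.178$\\\bottomrule
\end{tabular}
\end{table}

Since the ratio~$2$ is attainable for a single machine and for the makespan~\cite{Gra66}, one would hope for it here. We show that this is impossible under the Small Set Expansion Hypothesis (SSEH) of Raghavendra and Steurer~\cite{RS10}. Let $\gamma$ be the integrality gap of the time-indexed linear program. The optimal value can be estimated within a factor $\gamma+\eps$ in polynomial time, whereas the factor $\gamma-\eps$ is NP-hard under SSEH, and $2.09<\gamma<2.178$. We do not determine $\gamma$ exactly, and the $(\gamma+\eps)$-algorithm returns a value rather than a schedule.

For non-clairvoyant scheduling we give a complete and unconditional answer: the ratio~$3$ of Jäger and Warode is optimal, even among randomized algorithms. Table~\ref{tab2} summarizes the lower bounds.

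\begin{table}[t]
\caption{Lower bounds for $\mathrm P\mid\mathrm{prec},\mathrm{pmtn}\mid\sum w_jC_j$}
\label{tab2}
\centering
\begin{tabular}{lll}
\toprule
&old&new\\\midrule
approximation ratio&$2-\eps$ (variant of UGC) \cite{BK09}&$\gamma-\eps$, where $\gamma>2.09$ (SSEH)\\
competitive ratio&$2$ \cite{MPT94}&$3$ (tight)\\\bottomrule
\end{tabular}
\end{table}

\paragraph{Further related results.}
For a single machine with release dates, Sitters and Yang~\cite{SY18} gave a $(2+\eps)$-approximation. For non-preemptive scheduling of general jobs on parallel machines, Li~\cite{Li20} achieved $2+2\ln2+\eps$. Our hardness result applies to that problem, but our algorithm does not.

Svensson~\cite{Sve11} derived $(2-\eps)$-hardness for the non-preemptive makespan problem from the bipartite graphs of Bansal and Khot~\cite{BK09}. Bazzi and Norouzi-Fard~\cite{BN15} conjectured a multi-layer version of these graphs. They showed that it implies $(2-\eps)$-hardness for the preemptive makespan problem and excludes every constant ratio for the makespan on related machines. We need this multi-layer statement and prove it from SSEH, so their two consequences hold under SSEH as well. The proof builds on reductions of Raghavendra, Steurer, and Tulsiani~\cite{RST12} and of Manurangsi~\cite{Man17}, who treated the bipartite case. Integrality gaps have been turned into hardness results for other problems with hard constraints in~\cite{KMTV11}.

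Our non-clairvoyant lower bound combines the memoryless job sizes of Motwani, Phillips, and Torng~\cite{MPT94} with the idea of hiding long jobs among short ones, used for the makespan by Shmoys, Wein, and Williamson~\cite{SWW95}. Hidden paths in trees have been used for related machines~\cite{GKS21} and for maximum flow time~\cite{ADPZ26}. A lower bound of $2+10^{-5}$ was recently shown for the different model of scheduling under polyhedral rate constraints~\cite{JLZ26}.

\paragraph{Structure of the paper.}
Section~\ref{prelim} introduces the linear program. Section~\ref{unit} treats unit jobs, and Section~\ref{general} extends the result to arbitrary processing times. Section~\ref{hard} determines the approximability threshold, using a result on layered graphs that is proved in Appendix~\ref{layered}. Section~\ref{nonclair} contains the non-clairvoyant lower bound.

\section{Preliminaries and Notation}\label{prelim}

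An instance consists of $m$ machines, jobs $N=\{1,\dots,n\}$ with processing times $p_j$, release dates $r_j$, and weights $w_j\ge0$, and an acyclic set $A\subset N\times N$ of precedence constraints. Except in Section~\ref{nonclair}, the $p_j$ are positive integers and the $r_j$ are nonnegative integers. A job is \emph{available} if it is released and unfinished and all its predecessors are finished. A preemptive schedule processes available jobs at rates in $[0,1]$ that sum to at most~$m$. McNaughton's rule~\cite{McN59} realizes such rates with finitely many preemptions. We write $\opt(I)$ for the optimal value of a preemptive schedule for the instance~$I$, and $y^+$ for $\max\{y,0\}$.

Suppose that all $p_j=1$. Call $[t-1,t]$ \emph{slot}~$t$, and let $T\coloneqq n+\max_jr_j$. The time-indexed linear program has a variable $x_j(t)$ for the fraction of $j$ completed by time $t\in\{0,\dots,T\}$. It minimizes $\sum_jw_jC_j^{\lp}$, where $C_j^{\lp}\coloneqq\sum_{t=0}^T(1-x_j(t))$, subject to
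\begin{align*}
&0=x_j(0)=\dots=x_j(r_j)\le x_j(r_j+1)\le\dots\le x_j(T)=1&&(j\in N),\\
&x_j(t)\le x_i(t-1)&&((i,j)\in A,\ 1\le t\le T),\\
&\textstyle\sum_j\bigl(x_j(t)-x_j(t-1)\bigr)\le m&&(1\le t\le T).
\end{align*}
Its optimal value $\lp(I)$ is a lower bound for every schedule that assigns each job to one slot. For $\theta\in(0,1]$, the \emph{$\theta$-point} of $j$ is $C_j^\theta\coloneqq\min\{t\mid x_j(t)\ge\theta\}$. We have $\int_0^1C_j^\theta\dd\theta=C_j^{\lp}$, and $C_j^\theta\ge C_i^\theta+1$ for $(i,j)\in A$.

The \emph{head} $h_j$ is the earliest possible start of $j$, that is, the maximum of $r_j$ and all $h_i+1$ with $(i,j)\in A$. By induction, $x_j(t)=0$ for $t\le h_j$. Hence
\begin{equation}\label{capacity}
\sum_{i:\,h_i\ge s}x_i(t)\le m(t-s)\qquad\text{for all integers }0\le s\le t\le T.
\end{equation}

\section{Scheduling Unit Jobs on Identical Parallel Machines}\label{unit}

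In this section all $p_j=1$, and $\omega\coloneqq23/24$. Algorithm~\ref{alg1} rounds the linear program.

\begin{algorithm}[h]
\caption{List scheduling of unit jobs}
\label{alg1}
\begin{algorithmic}
\State Compute an optimal solution $x$ of the linear program.
\State Draw $\theta\in(0,1]$ with density $2\theta$, and set $d_j\gets C_j^{\omega\theta}$ for all $j\in N$.
\For{$t=1,2,\dots$}
\State process in slot $t$ the $m$ available jobs with smallest $d_j$, breaking ties by index
\Statex\hspace{\algorithmicindent}(all available jobs if there are fewer than $m$).
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:unit}
Algorithm~\ref{alg1} satisfies $\E[C_j]\le\alpha\,C_j^{\lp}$ for every job $j$, where $\alpha\coloneqq2/\omega^2=1152/529<2.1777$.
\end{theorem}

The priorities change only when $\omega\theta$ passes one of the values $x_j(t)$. Trying all possibilities therefore gives a schedule of value at most $\alpha\,\lp(I)$ deterministically, in time polynomial in $T$ and the input size.

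The proof begins with a refinement of the usual list scheduling bound. A job with a small head can delay $j$ only if its priority value is correspondingly smaller than $d_j$.

\begin{lemma}\label{lem:list}
For every $\theta$ and every job $j$ there is an integer $D$ with $0\le D\le h_j$ such that
\[
C_j\le1+D+\frac1m\bigl|\{i\in N\mid d_i\le d_j-(D-h_i)^+\}\bigr|.
\]
\end{lemma}
\begin{proof}
Let $K\coloneqq C_j-1$ and $e_K\coloneqq d_j$. For $k=K,\dots,1$, call slot $k$ \emph{blocked} if it contains $m$ jobs $i$ with $d_i\le e_k$. Set $e_{k-1}\coloneqq e_k$ if it is blocked, and $e_{k-1}\coloneqq e_k-1$ otherwise. Let $s_k$ be the number of unblocked slots among $1,\dots,k$, and let $D\coloneqq s_K$. Then $e_k=d_j-(D-s_k)$. We claim that for $0\le k\le K$,
\begin{equation}\label{invariant}
C_i>k\ \text{ and }\ d_i\le e_k\quad\Longrightarrow\quad h_i\ge s_k.
\end{equation}
This is clear for $k=0$, and it is inherited from $k-1$ if slot $k$ is blocked. Suppose that slot $k$ is unblocked and that $i$ satisfies the premise. If $i$ were available in this slot, the algorithm would have filled it with $m$ jobs of priority value at most $d_i$, making it blocked. So either $h_i\ge r_i\ge k\ge s_k$, or there is an arc $(i',i)\in A$ with $C_{i'}>k-1$. In the second case $d_{i'}\le d_i-1\le e_{k-1}$, and induction gives $h_i\ge h_{i'}+1\ge s_{k-1}+1=s_k$. This proves the claim.

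For $i=j$ and $k=K$, the claim gives $D\le h_j$. If $i$ runs in a blocked slot $k$, then \eqref{invariant} for $k-1$ gives $h_i\ge s_{k-1}=s_k$. Thus $d_i\le e_k\le d_j-(D-h_i)^+$. The lemma follows because $C_j$ equals $1+D$ plus the number of blocked slots.
\end{proof}

Fix a job $j$. Write $h\coloneqq h_j+1$ and $c(\theta)\coloneqq C_j^{\omega\theta}\ge h$, and let $D(\theta)$ be the integer from Lemma~\ref{lem:list}. Both $c$ and $D$ are step functions, and $c$ is nondecreasing. For integers $s\ge0$ and $t$, define
\[
t_s(\theta)\coloneqq c(\theta)-(D(\theta)-s)^+,\qquad
u(t)\coloneqq\bigl|\{\theta\in(0,1]\mid c(\theta)<t\}\bigr|,\qquad
\Delta_s(\theta)\coloneqq\theta-u(t_s(\theta)).
\]
Here $|\cdot|$ denotes Lebesgue measure, and $\Delta_s(\theta)\ge0$ because $t_s(\theta)\le c(\theta)$. The set in Lemma~\ref{lem:list} is
\[
J(\theta)\coloneqq\{i\in N\mid x_i(t_{h_i}(\theta))\ge\omega\theta\}.
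\]
Thus $\Delta_s(\theta)$ measures how far a job of $J(\theta)$ with head $s$ is ahead of $j$ in the linear program.

Let $\ell\coloneqq2(1-\omega)/\omega=2/23$ and $\bar z\coloneqq(\omega-\ell)/2=481/1104$. For $0\le s<h$, let $z_s$ be the largest $z\in[0,\bar z]$ with
\begin{equation}\label{threshold}
\int_z^1\min\{z,\Delta_s(\theta),\theta-z\}\dd\theta\ge\frac{z^2}2.
\end{equation}
For $s\ge h$, set $z_s\coloneqq0$. Since $\Delta_s$ is nonincreasing in $s$, so is $z_s$. The next two lemmas bound the two parts of the estimate in Lemma~\ref{lem:list}. The sum of the $z_s$ occurs in them with opposite signs.

\begin{lemma}\label{lem:work}
$\displaystyle\frac\omega m\,\E\bigl[|J(\theta)|\bigr]\le2\int_0^1c(\theta)\dd\theta-2\sum_sz_s$.
\end{lemma}
\begin{proof}
Fix a job $i$, and put $s\coloneqq h_i$, $z\coloneqq z_s$, $\Theta\coloneqq\{\theta\mid i\in J(\theta)\}$, and $y(\theta)\coloneqq x_i(c(\theta))/\omega$. We first show that
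\begin{equation}\label{perjob}
\int_z^1y(\theta)\dd\theta\ge\int_\Theta\theta\dd\theta.
\end{equation}
If $\theta'\in\Theta$, then $y(\theta)\ge\theta'$ whenever $c(\theta)\ge t_s(\theta')$. This is the case for $\theta\ge\theta'$ and for $\theta>\theta'-\Delta_s(\theta')$. With $\sigma(\theta)\coloneqq\sup(\Theta\cap(0,\theta])$ and $\sup\emptyset\coloneqq0$, it follows that
\[
y(\theta)\ge\sigma(\theta)+\bigl|\{\theta'\in\Theta\mid\theta'-\Delta_s(\theta')<\theta<\theta'\}\bigr|,
\]
because $\sigma(\theta)\le\min\{\theta,y(\theta)\}$ and the set on the right lies in $(\theta,y(\theta)]$. On $[z,1]$ we have $\sigma(\theta)=\theta$ for $\theta\in\Theta$, and $\sigma(\theta)\ge\sigma(z)$ otherwise. Integrating and exchanging the order of integration gives
\begin{align*}
\int_z^1y(\theta)\dd\theta
&\ge\int_{\Theta\cap[z,1]}\bigl(\theta+\min\{\Delta_s(\theta),\theta-z\}\bigr)\dd\theta+\sigma(z)\,\bigl|[z,1]\setminus\Theta\bigr|\\
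&\ge\int_{\Theta\cap[z,1]}\theta\dd\theta+\int_z^1\min\{\sigma(z),\Delta_s(\theta),\theta-z\}\dd\theta.
\end{align*}
If $z=0$, this proves \eqref{perjob}. Otherwise, the last integral is at least $\sigma(z)/z$ times the one in~\eqref{threshold}. It is therefore at least $\sigma(z)z/2\ge\sigma(z)^2/2\ge\int_{\Theta\cap(0,z]}\theta\dd\theta$, and \eqref{perjob} follows again.

Now let $s(\theta)$ be the number of $s\ge0$ with $z_s>\theta$. Then $s(\theta)\le h\le c(\theta)$ and $\int_0^1s(\theta)\dd\theta=\sum_sz_s$. By monotonicity, $z_{h_i}\le\theta$ holds exactly when $h_i\ge s(\theta)$. Summing \eqref{perjob} over all jobs and using \eqref{capacity}, we obtain
\[
\frac\omega2\,\E\bigl[|J(\theta)|\bigr]\le\int_0^1\sum_{i:\,h_i\ge s(\theta)}x_i(c(\theta))\dd\theta\le m\int_0^1\bigl(c(\theta)-s(\theta)\bigr)\dd\theta.\qedhere
\]
\end{proof}

If $z_s$ is small, then $\Delta_s$ is mostly small, which forces the values of $c$ to be spread out. We charge this to $c(1)$.

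\begin{lemma}\label{lem:chain}
$\omega\,\E[1+D(\theta)]\le2\sum_sz_s+\ell\,c(1)$.
\end{lemma}
\begin{proof}
Let $a\coloneqq1.34$, $b\coloneqq1.5$, and $k(z)\coloneqq a-bz$. For $y\ge0$, define
\[
H(y)\coloneqq\sup_{0<z\le\bar z}k(z)\,(1-2y/z)^+.
\]
Maximizing over $z$ shows that $H(y)=(\sqrt a-\sqrt{2by})^2$ for $y\le b\bar z^2/(2a)$, and $H(y)=k(\bar z)(1-2y/\bar z)^+$ for larger $y$. With $\xi\coloneqq b\bar z/a$ and $k(\bar z)>0.686$, this gives
\[
\int_0^\infty H(y)\dd y=\frac{a^2}b\Bigl(\int_0^\xi v(1-v)^2\dd v+\frac{\xi(1-\xi)^3}4\Bigr)=\frac{a^3-k(\bar z)^3}{12ab}<0.0864<\ell.
\]
For $0\le s<h$, let $B_s\coloneqq\{\theta\mid D(\theta)\ge s\}$. Put $H_s(\theta)\coloneqq H(\Delta_s(\theta))$ if $t_s(\theta)>h$, and $H_s(\theta)\coloneqq0$ otherwise. For fixed $\theta$, the times $t_s(\theta)$ with $0\le s\le D(\theta)$ are distinct and at most $c(1)$. Hence
\begin{equation}\label{pertime}
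\sum_{s=0}^{h-1}\int_{B_s}H_s(\theta)\dd\theta\le\sum_{t=h+1}^{c(1)}\int_{u(t)}^1H(\theta-u(t))\dd\theta\le\ell\,(c(1)-h).
\end{equation}
We will show that for each $s<h$,
\begin{equation}\label{perhead}
\int_{B_s}\bigl(2\omega\theta-H_s(\theta)\bigr)\dd\theta\le\ell+2z_s.
\end{equation}
Since $\E[1+D(\theta)]=\sum_{s<h}\int_{B_s}2\theta\dd\theta$, the lemma follows by summing \eqref{perhead} and adding \eqref{pertime}.

If $z_s=\bar z$, then \eqref{perhead} holds because $\ell+2\bar z=\omega$. Otherwise, take any $z\in(z_s,\bar z]$, so that \eqref{threshold} fails. Write $k=k(z)$ and $\psi(\theta)\coloneqq k\min\{1,2(\theta-z)^+/z\}$. Then
\[
\psi(\theta)\le H_s(\theta)+\frac{2k}z\min\{z,\Delta_s(\theta),(\theta-z)^+\}.
\]
Indeed, this is immediate if the minimum equals $z$ or $(\theta-z)^+$. In the remaining case $\Delta_s(\theta)<\theta$, so $u(t_s(\theta))>0$ and thus $t_s(\theta)>h$. Then $H_s(\theta)\ge k(1-2\Delta_s(\theta)/z)$, and the right side is at least~$k$.

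As \eqref{threshold} fails and $\int_0^1\psi=k(1-5z/4)$, the left side of \eqref{perhead} is at most
\[
\int_0^1(2\omega\theta-\psi(\theta))^+\dd\theta+kz=\omega-k\Bigl(1-\frac{9z}4\Bigr)+\Gamma,
\qquad\text{where }\ \Gamma\coloneqq\int_0^1(\psi(\theta)-2\omega\theta)^+\dd\theta.
\]
This is at most $\ell+2z$ provided that $\Gamma\le g(z)\coloneqq k(1-9z/4)+2z-2\bar z$. Expanding gives
\[
g(z)\ge0.4686-2.515z+3.375z^2>0,
\]
where the last polynomial has negative discriminant. If $k\le3\omega z$, then $\Gamma=0$. Otherwise $z<0.31$, and $\Gamma$ is at most the area of a triangle of height $k-3\omega z$ with slopes $2k/z-2\omega$ and $-2\omega$. So
\[
\Gamma\le\frac{k(k-3\omega z)^2}{4\omega(k-\omega z)}\le\frac{(k-3\omega z)(k-2\omega z)}{4\omega}\le0.4685-2.72z+3.9z^2.
\]
Thus $g(z)-\Gamma\ge z(0.205-0.525z)\ge0$. Letting $z$ decrease to $z_s$ proves \eqref{perhead}.
\end{proof}

The three lemmas together give
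\[
\E[C_j]\le\frac2\omega\int_0^1c(\theta)\dd\theta+\frac\ell\omega\,c(1)
=\frac2{\omega^2}\Bigl(\omega\int_0^1c(\theta)\dd\theta+(1-\omega)\,c(1)\Bigr)\le\frac2{\omega^2}\int_0^1C_j^\theta\dd\theta,
\]
which proves Theorem~\ref{thm:unit}.

\section{Preemptive Scheduling with Arbitrary Processing Times}\label{general}

Splitting jobs into chains of unit jobs takes pseudopolynomial time. We avoid this by first separating time scales with a standard shifting argument; a similar decomposition is used in~\cite{SY18}.

\begin{lemma}\label{lem:reduction}
Fix $\eps$ with $1/\eps\in\{2,3,\dots\}$. Given an instance $I$, one can compute in polynomial time unit-job instances $I_k$ with polynomially bounded release dates, and numbers $\zeta_k>0$, with the following properties.
\begin{enumerate}
\item[(a)] $\sum_k\zeta_k\lp(I_k)\le(1+3\eps)\opt(I)$.
\item[(b)] Preemptive schedules of values $V_k$ for the $I_k$ can be combined in polynomial time into a schedule for $I$ of value at most $(1+\eps)\sum_k\zeta_kV_k+24\eps\opt(I)$.
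\end{enumerate}
If all release dates in $I$ are zero, the same holds for the $I_k$.
\end{lemma}
\begin{proof}
Compute a $3$-approximate schedule~\cite{HSSW97}, with completion times $\bar C_j$ and value $\bar V$. Let $b\coloneqq\eps^{-2}$ and $\tau_k\coloneqq b^{kb+v}$ for $k\in\mathbb Z$. By averaging, we can choose $v\in\{0,\dots,b-1\}$ so that the jobs with $\bar C_j\in\bigcup_k(\tau_k,b\tau_k]$ contribute at most $\bar V/b$ to $\bar V$. Let $N_k\coloneqq\{j\mid\tau_k<\bar C_j\le\tau_{k+1}\}$. No precedence constraint leads to an earlier class.

For each nonempty $N_k$, put $\zeta_k\coloneqq\eps\tau_k/(2n(n+1))$. Measure time in units of $\zeta_k$, round processing times and release dates up to integers, and replace each job of $N_k$ by a chain of unit jobs whose last member carries the weight. This defines $I_k$. Its size and its release dates are polynomially bounded because $p_j,r_j\le b^b\tau_k$ for $j\in N_k$.

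For (a), restrict an optimal schedule to $N_k$ and cut it at the release dates and completion times into at most $2n$ intervals. In each interval, round the work done on every job up to a multiple of $\zeta_k$. Round the length of the interval up in the same way and add $n\zeta_k$. McNaughton's rule now yields a schedule for $I_k$ in whole slots. Each job is delayed by at most $2n(n+1)\zeta_k\le\eps\bar C_j$. Summing over all jobs proves~(a).

For (b), follow the given schedule for $N_k$, in the original time units, until time $\tau_{k+1}/\eps$. Then finish $N_k$ by following the $3$-approximate schedule, which takes time at most $\tau_{k+1}$. Completion times grow by a factor of at most $1+\eps$, and the class is finished by time $2\tau_{k+1}/\eps$. Concatenating these schedules delays $N_k$ by at most $4\tau_k/\eps$. This is at most $4\eps\bar C_j$ if $\bar C_j>b\tau_k$, and at most $4\bar C_j/\eps$ otherwise. The total weighted delay is at most $8\eps\bar V\le24\eps\opt(I)$.
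\end{proof}

Applying Theorem~\ref{thm:unit} to each $I_k$, with $\eps$ sufficiently small, gives the main algorithmic result.

\begin{corollary}\label{cor:main}
The problem $\mathrm P\mid r_j,\mathrm{prec},\mathrm{pmtn}\mid\sum w_jC_j$ has a deterministic polynomial-time $2.178$-approximation algorithm.
\end{corollary}

\section{The Approximability Threshold}\label{hard}

From now on there are no release dates. Let $\gamma$ be the supremum of $\opt(I)/\lp(I)$ over all unit-job instances with $\lp(I)>0$. By Theorem~\ref{thm:unit}, $\gamma\le\alpha$. The following example shows that $\gamma>2$.

\begin{example}\label{exa:gap}
Let $L$ be large and $m\coloneqq L+1$. The unit jobs form a sequence of stages, and every job of a stage precedes every job of the next. There are $L-1$ \emph{rounds}, each consisting of a wide stage of $2L^2$ jobs followed by $L-1$ stages of one job. After them come a wide stage of $3L^3$ jobs and one final job. The final job has weight~$1$, and all other weights are~$0$. Since stages cannot overlap,
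\[
\opt\ge(L-1)\Bigl(\frac{2L^2}m+L-1\Bigr)+\frac{3L^3}m=(6-o(1))L^2.
\]

Let the random variable $V$ have the density $\varphi$ that equals $1/3$ on $[1,1.7]$, decreases linearly to $1/5$ on $[1.7,2.7]$, and equals $1/5$ on $[2.7,5.2]$. Then $\Pr[V\le2.7]=1/2$ and $\E[V]=2579/900$. Put $U\coloneqq0$ if $V\le2.7$, and $U\coloneqq V-1$ otherwise. Checking the intervals $(0,1)$, $(1,1.7)$, $(1.7,2.7)$, and $(2.7,\infty)$ shows that for almost all $y>0$,
\[
2\Pr[U<y\le U+1]+3\varphi(y)\le1.
\]

Draw $\xi$ independently and uniformly from $(0,L]$. Ignoring the number of machines, run the rounds at one stage per slot, beginning in slot $\lceil L^2U+\xi\rceil$. They end before slot $\lceil L^2V\rceil$. Put the last wide stage in that slot and the final job in the next. The expected number of jobs from wide stages in slot $t$ is at most
\[
\int_{t-1}^t\Bigl(\frac{2L^2}L\Pr[U<y/L^2\le U+1]+\frac{3L^3}{L^2}\,\varphi(y/L^2)\Bigr)\dd y\le L,
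\]
and each slot contains at most one other job. So the probabilities of completion by time $t$ form a feasible solution of the linear program, of value at most $L^2\E[V]+2$. Hence $\gamma\ge5400/2579>2.09$.
\end{example}

\begin{theorem}\label{thm:threshold}
Let $\eps>0$.
\begin{enumerate}
\item[(a)] For every instance $I$ of $\mathrm P\mid\mathrm{prec},\mathrm{pmtn}\mid\sum w_jC_j$, one can compute in polynomial time a number $V$ with $V\le\opt(I)\le(\gamma+\eps)V$.
\item[(b)] Under SSEH, it is NP-hard to approximate the optimal value within a factor $\gamma-\eps$. This holds for unit jobs, whether or not preemption is allowed.
\end{enumerate}
In particular, under SSEH there is no $2.09$-approximation algorithm unless $\mathrm P=\mathrm{NP}$.
\end{theorem}

For part (b) we use the following result. SSEH is stated, and the result is proved, in Appendix~\ref{layered}.

\begin{theorem}\label{thm:layered}
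Assume SSEH, and fix integers $k,Q\ge2$ and a rational $\delta\in(0,1/4)$. Consider digraphs with layers $\cL_1,\dots,\cL_k$ of a common size $B$, where $\delta B$ is an integer and each arc leads from a layer to the next. It is NP-hard to distinguish the following cases.
\begin{description}
\item[Yes:] Some vertices can be given labels from $\{1,\dots,Q\}$ so that all in-neighbors of a labeled vertex carry its label. In each layer, at most $\delta B$ vertices are unlabeled, and each label occurs at most $(1+\delta)B/Q$ times.
\item[No:] Any two sets of at least $\delta B$ vertices in consecutive layers are joined by an arc.
\end{description}
\end{theorem}

Assigning the label $Q$ to all unlabeled vertices, for sufficiently small $\delta$, gives the $k$-partite hypothesis of~\cite{BN15}.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
For (a), apply Lemma~\ref{lem:reduction} with a small $\eps'$, and return $V\coloneqq\sum_k\zeta_k\lp(I_k)/(1+3\eps')$. Then $V\le\opt(I)$. Applying part~(b) of the lemma to optimal schedules gives $(1-24\eps')\opt(I)\le(1+\eps')(1+3\eps')\gamma V$.

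For (b), fix a unit-job instance $I$ with $\opt(I)/\lp(I)>\gamma-\eps$, with the jobs numbered in topological order. Let $Q\ge2$ be a common denominator of an optimal solution $x$, and put $\sigma_q(j)\coloneqq C_j^{q/Q}$ for $q=1,\dots,Q$. Each $\sigma_q$ respects the precedence constraints and uses slots $1,\dots,n$. For every $t$, at most $Qm$ pairs $(q,j)$ have $\sigma_q(j)=t$. The average of $\sigma_q(j)$ over $q$ is $C_j^{\lp}$.

Let $\delta$ be small and $L$ large. Given a graph from Theorem~\ref{thm:layered} with $n+1$ layers, build an instance with $(1+\delta)Bm$ machines. For each $j\in N$ it has the following jobs.
\begin{itemize}
\item For each $v\in\cL_j$ there is a \emph{copy} $(j,v)$, which is a chain of $L$ unit jobs of weight~$0$.
\item For each $v\in\cL_{n+1}$ there is a \emph{terminal} $(j^+,v)$, which is a unit job of weight~$w_j$.
\end{itemize}
If the graph has a path from $v$ to $v'$, then $(j,v)$ precedes $(j^+,v')$, and $(i,v)$ precedes $(j,v')$ for $(i,j)\in A$, whenever these jobs exist.

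In the yes-case, divide time into blocks of $L+n$ slots. Run $(j,v)$ in the first $L$ slots of block $\sigma_q(j)$ if $v$ has label $q$, and of block $n+j$ if $v$ is unlabeled. Each block receives at most $(1+\delta)Bm$ copies, and the precedence constraints hold because all ancestors of a labeled vertex have its label. Run each terminal in the last $n$ slots of the first block in which it becomes available. These slots have room for all $nB$ terminals. This non-preemptive schedule has value at most
\begin{equation}\label{yes}
(L+n)B\Bigl((1+\delta)\lp(I)+2n\delta\sum_jw_j\Bigr).
\end{equation}

In the no-case, a set of $\delta B$ vertices in one layer has more than $(1-\delta)B$ out-neighbors. So any two such sets in different layers are joined by a path. Consider any preemptive schedule. Among the copies of $j$, let $a_j$ be the $\delta B$-th smallest start time and $b_j$ the $\delta B$-th largest completion time. The path property gives $b_i\le a_j$ for $(i,j)\in A$. It also shows that fewer than $\delta B$ terminals of $j$ finish before $b_j$.

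At least $(1-2\delta)B$ copies of $j$ run entirely within $[a_j,b_j]$. At each time, give $j$ the total rate of these copies divided by $(1+\delta)B$. These rates are at most~$1$ and sum to at most~$m$. Job $j$ receives at least $L(1-2\delta)/(1+\delta)$ units of processing, all within $[a_j,b_j]$. After rescaling time, we obtain a feasible schedule for $I$. The given schedule therefore has value at least
\begin{equation}\label{no}
(1-\delta)B\sum_jw_jb_j\ge(1-\delta)BL\,\frac{1-2\delta}{1+\delta}\,\opt(I).
\end{equation}
For small $\delta$ and large $L$, the ratio of the right side of \eqref{no} to \eqref{yes} exceeds $\gamma-\eps$.
\end{proof}

\section{Non-clairvoyant Scheduling on Identical Parallel Machines}\label{nonclair}

We use the model of~\cite{JW24}. The algorithm knows the weights and the whole precedence graph, and it learns a processing time $p_j\ge0$ when the job is completed. Jäger and Warode~\cite[Theorem~4.1]{JW24} give a deterministic algorithm that is $3$-competitive for every $m$.

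\begin{theorem}\label{thm:nonclair}
For every $\rho<3$ and all sufficiently large $m$, no randomized non-clairvoyant algorithm on $m$ machines is $\rho$-competitive, even against an oblivious adversary.
\end{theorem}

The instance consists of independent projects, each with an unknown amount of parallel work and one long job. The algorithm loses a factor of~$2$ on the parallel work. It finds the long job only after doing almost all of that work, whereas an optimal schedule overlaps the two.

\begin{proof}
We choose parameters in the order $q,\eps,H,g,k,m$, where $q,\eps\in(0,1)$ are small and the others are large integers. Let $W\coloneqq m^2$.

\emph{The instance.} There are $g$ projects. For each sequence $\sigma$ of at most $H$ subsets of $\{1,\dots,W\}$ of size $k$, project $i$ has a \emph{gate} $(i,\sigma)$. If $\sigma$ has length less than $H$, this gate precedes $W$ \emph{search jobs} $(i,\sigma,1),\dots,(i,\sigma,W)$. The gate $(i,\sigma X)$ is preceded by the search jobs $(i,\sigma,v)$ with $v\in X$. Each project ends with a job of weight~$1$ that succeeds all its other jobs. All other weights are~$0$.

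Independently for each project, draw uniformly random $k$-subsets $X_{i,1},\dots,X_{i,H}$ and a depth $N_i\in\{1,\dots,H\}$ with $\Pr[N_i\ge l]=(1-q)^{l-1}$ for $1\le l\le H$. For $l\le N_i$, \emph{level} $l$ consists of the $W$ search jobs following the gate $(i,X_{i,1}\cdots X_{i,l-1})$. They have processing time~$1$. Define
\[
A_i\coloneqq\sum_{i'\ne i:\,N_{i'}\le N_i}N_{i'},\qquad L_i\coloneqq\E[A_i\mid N_i].
\]
The gate $(i,X_{i,1}\cdots X_{i,N_i})$ is the \emph{long job}, with processing time $mL_i$. All remaining processing times are~$0$; any sufficiently small positive number would also work. Put $b\coloneqq\E[N_1]$ and $a\coloneqq\E[N_2\mathbf 1_{N_2\le N_1}]$, so that $\E[L_i]=\E[A_i]=(g-1)a$.

\emph{The algorithm's value.} By Yao's principle, it suffices to consider a deterministic algorithm. It \emph{passes} level $l$ of project $i$ when it has completed the jobs of that level indexed by $X_{i,l}$. At that moment we tell it $X_{i,l}$ and whether $N_i=l$. These announcements determine everything else it observes, since $L_i$ depends only on $N_i$.

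Call a pass \emph{cheap} if fewer than $(1-\eps)W$ jobs of the level are complete when it occurs. Fix all random choices except $X_{i,l}$. Until the level is passed, the run does not depend on $X_{i,l}$. A cheap pass therefore requires $X_{i,l}$ to lie in a fixed set of fewer than $(1-\eps)W$ indices, which has probability at most $(1-\eps)^k$. Choose $k$ so that $2H(1-\eps)^k\le\eps$.

Let $F_i$ be the time at which project $i$ passes level $N_i$. For two projects $i\ne i'$, list their passes chronologically, breaking ties by project. Given the past, each of the first $H-1$ passes is the last one of its project with probability~$q$. So the expected number of passes up to and including the first such pass is at least~$b$. In expectation, at most $\eps\le\eps b$ of them are cheap. The expected work done on the two projects by time $\min\{F_i,F_{i'}\}$ is thus at least $(1-\eps)^2Wb$.

For every $i$, the quantity $mF_i$ is at least the total work done by time $F_i$. Summing over $i$ and grouping by pairs gives $m\,\E[\sum_iF_i]\ge\binom g2(1-\eps)^2Wb$. Project $i$ cannot finish before $F_i+mL_i$, so the expected value of the algorithm is at least
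\begin{equation}\label{algvalue}
mg(g-1)\Bigl(\frac{(1-\eps)^2b}2+a\Bigr).
\end{equation}

\emph{The optimal value.} For $m>gk$, a clairvoyant schedule can pass all levels by time $H$. It then runs the long jobs on $g$ machines and the remaining search jobs on the other $m-g$ machines, taking the projects in order of nondecreasing $N_i$. Project $i$ finishes by
\[
H+1+\max\Bigl\{mL_i,\ \frac W{m-g}(N_i+A_i)\Bigr\}.
\]
Given $N_i$, the variable $A_i$ is a sum of $g-1$ independent terms in $[0,H]$. Hence $\E|A_i-L_i|\le H\sqrt g$, and
\begin{equation}\label{optvalue}
\limsup_{m\to\infty}\frac{\E[\opt]}m\le g\bigl((g-1)a+H\sqrt g+H\bigr).
\end{equation}
As $g\to\infty$, the lower bound on the competitive ratio given by \eqref{algvalue} and \eqref{optvalue} tends to $1+(1-\eps)^2b/(2a)$. As $H\to\infty$,
\[
b\to\frac1q,\qquad a\to\sum_{l\ge1}lq(1-q)^{2l-2}=\frac1{q(2-q)^2}.
\]
The bound therefore tends to $1+(1-\eps)^2(2-q)^2/2$, which exceeds $\rho$ for small $q$ and $\eps$.
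\end{proof}

\section{Conclusion}

On a single machine, knowledge of the processing times does not improve the ratio attainable in polynomial time, under the hypothesis of~\cite{BK09}. On parallel machines it does: the best competitive ratio is~$3$, while a polynomial-time algorithm achieves $2.178$. Under SSEH, the parallel problem is also strictly harder to approximate than both the single-machine problem and the makespan problem.

Two questions remain. The first is the value of $\gamma\in[5400/2579,\,1152/529]$; we have no reason to expect either bound to be tight. The second is whether a schedule within a factor $\gamma+\eps$ of the optimum can be found in polynomial time.

\appendix

\section{Hardness of the Layered Graph Problem}\label{layered}

For a regular graph $G=(V,E)$, let $e(X,Y)$ be the probability that a uniformly random vertex lies in $X$ and a uniformly random neighbor of it lies in $Y$. SSEH~\cite{RS10} asserts that for every $\eta>0$ there is a $\mu\in(0,1)$ for which it is NP-hard to distinguish the following cases.
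\begin{description}
\item[Yes:] Some $S\subseteq V$ with $|S|=\mu|V|$ has $e(S,V\setminus S)\le\eta\mu$.
\item[No:] Every $S\subseteq V$ with $|S|=\mu|V|$ has $e(S,S)\le\eta\mu$.
\end{description}
We may assume that $|V|$ is large. A random set of size $\mu|V|$ then has $\E[e(S,S)]\ge\mu^2/2$, so $\mu\le2\eta$, as otherwise there would be no large no-instances. In the no-case, for every fixed integer $M$,
\begin{equation}\label{sse}
|U|\le M\mu|V|\quad\Longrightarrow\quad e(U,U)\le9M^2\eta\mu.
\end{equation}
To see this, split $U$ into $3M$ parts of size at most $\mu|V|/2$ and apply the no-condition to a superset of each union of two parts.

Our construction uses randomly permuted tuples with noise, as in~\cite{RST12,Man17}. The obstacle to using many layers, pointed out in~\cite{BN15}, is that labeling errors spread from one layer to the next. We control them by sampling a bounded number of in-neighbors and making the noise in each layer much smaller than the inverse in-degree of the next. The soundness proof is an ``it ain't over till it's over'' argument in the sense of~\cite{MOO10}. We give a direct martingale proof for our setting; for a martingale proof on the Boolean cube, see~\cite{EWW23}.

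\begin{proof}[Proof of Theorem~\ref{thm:layered}]
Choose constants in the order
\[
c,\ K,\quad\nu_k,\tau_k,t_k,\quad\nu_{k-1},\tau_{k-1},t_{k-1},\quad\dots,\quad\nu_2,\tau_2,t_2,\quad\nu_1,\ \eta.
\]
The integers $c,K,t_i$ are sufficiently large, and the others sufficiently small, in terms of $k,Q,\delta$ and all earlier constants. Given an instance $G$ for this $\eta$, let $R\coloneqq\lceil c/\mu\rceil$ and $R_i\coloneqq\lceil\nu_iR\rceil$. Then $c\le R\mu\le2c$ and $R_i\mu\le3c\nu_i$.

\emph{Construction.} A vertex of layer $i$ consists of a tuple $(a_1,\dots,a_{R+R_1})\in V^{R+R_1}$ and a \emph{seed}, and all combinations occur. In layer~$1$ the seed is empty. For $i\ge2$, the seed records the outcome of the following uniform and independent choices. First choose a \emph{pool} $P_r\in V^K$ for each $r$ with $R-R_i<r\le R$. Then, using these same pools, generate $t_i$ in-neighbors, each as follows.
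\begin{enumerate}
\item Take $(a_1,\dots,a_R)$ and replace each of its last $R_i$ entries by a random entry of the corresponding pool.
\item Replace each of the $R$ entries by a random neighbor in $G$.
\item Append $R_1$ random vertices of $G$, permute the tuple randomly, and add a random seed of layer $i-1$.
\end{enumerate}
The layers have polynomial size. For a uniformly random vertex of layer $i$, each generated in-neighbor is uniform in layer $i-1$. We prove the two properties in terms of fractions of layers. They are preserved if every vertex is replaced by a number of twins depending only on its layer, which gives a common size $B$ with $\delta B$ integral.

\emph{The yes-case.} The \emph{count} of a vertex is the number of entries of its tuple that lie in $S$. Recursively, call a vertex \emph{good} if all its in-neighbors are good and have the same count as it has. Label each good vertex by its count modulo $Q$.

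The count of a random vertex is binomial with parameters $R+R_1$ and $\mu\le1/2$. Its Fourier coefficient at any $Q$-th root of unity other than $1$ has absolute value at most $\exp(-c(1-\cos(2\pi/Q))/2)$. For large $c$, each label therefore occurs on at most a $(1+\delta)/Q$ fraction of each layer.

Let $\eps_i$ be the fraction of vertices in layer $i$ that are not good, so $\eps_1=0$. The count of an in-neighbor can differ only if a discarded entry, a pool entry, or an appended entry lies in $S$, or if a move in step~2 crosses the boundary of $S$. Hence
\[
\eps_i\le\bigl((K+1)R_i+R_1\bigr)\mu+t_i\bigl(2R\eta\mu+R_1\mu+\eps_{i-1}\bigr).
\]
By the order in which the constants were chosen, induction gives $\eps_i\le3c(K+2)\nu_i\le\delta$.

\emph{The no-case.} Fix $i\ge2$ and a set $X$ containing at least a $\delta$ fraction of layer $i-1$. Write $\tau\coloneqq\tau_i$. Let $f(a_1,\dots,a_R)$ be the probability that steps~2 and~3, applied to this tuple, produce a vertex of $X$. The function $f$ is symmetric, takes values in $[0,1]$, and has mean at least $\delta$.

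We first bound the effect of a single argument. Let $\Psi\colon V\to[0,1]$ be any average of functions obtained from $f$ by fixing all arguments but one. With $M\coloneqq\lceil2/(\tau^2c\nu_1)\rceil$, we claim that
\begin{equation}\label{smalljump}
\Pr_{a\in V}\bigl[|\Psi(a)-\E\Psi|>2\tau\bigr]\le9M^2\eta\mu/\tau.
\end{equation}
By steps~2 and~3, $\Psi(a)$ is the average over the neighbors $b$ of $a$ of a function $\psi(b)=\E[\phi(b,b_1,\dots,b_{R_1})]$. Here $b_1,\dots,b_{R_1}$ are independent and uniform, and $\phi$ is symmetric with values in $[0,1]$. The projections of $\phi-\E\phi$ onto its individual arguments are orthogonal, and each has variance $\operatorname{Var}\psi$. Hence $\operatorname{Var}\Psi\le\operatorname{Var}\psi\le1/R_1$.

Let $U\coloneqq\{a\mid|\Psi(a)-\E\Psi|>2\tau\}$ and $U'\coloneqq\{b\mid|\psi(b)-\E\psi|>\tau\}$. By Chebyshev's inequality, $|U\cup U'|\le M\mu|V|$. Every vertex of $U$ has at least a $\tau$ fraction of its neighbors in $U'$. So \eqref{sse} gives $\tau|U|/|V|\le e(U,U')\le9M^2\eta\mu$, which is \eqref{smalljump}.

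Now draw pools $P_1,\dots,P_R\in V^K$ and indices $\xi_1,\dots,\xi_R\in\{1,\dots,K\}$ independently and uniformly. Consider the martingale
\[
Z_r\coloneqq\E\bigl[f(P_1(\xi_1),\dots,P_R(\xi_R))\bigm|P_1,\dots,P_R,\ \xi_1,\dots,\xi_r\bigr],
\]
and put $R'\coloneqq R-R_i$. Given the tuple and the pools of a random vertex of layer $i$, its in-neighbors lie in $X$ independently, with a probability that is distributed as $Z_{R'}$. It suffices to prove
\begin{equation}\label{notover}
\Pr[Z_{R'}<8\tau]\le3\delta/4.
\end{equation}
Indeed, we choose $t_i$ so that $(1-8\tau)^{t_i}<\delta/4$. Then less than a $\delta$ fraction of layer $i$ has no in-neighbor in $X$, as required. To prove \eqref{notover}, we bound three events by $\delta/4$ each.

First, shift all indices $\xi_r$ by the same amount modulo $K$. For fixed indices, the $K$ shifts select independent uniform tuples, and $Z_0$ is the expectation over the indices of the average of $f$ on these tuples. Thus $\operatorname{Var}Z_0\le1/(4K)$, and $\Pr[Z_0<\delta/2]\le\delta/4$ for $K\ge4/\delta^3$.

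Second, call step $r+1$ \emph{rough} if $Z_r\ge8\tau$ and some value of $\xi_{r+1}$ would give $Z_{r+1}<Z_r/2$. The possible values of $Z_{r+1}$ are the values on $P_{r+1}$ of a function $\Psi$ as in \eqref{smalljump}, and this function is independent of $P_{r+1}$. In a rough step, two of these values differ by more than $4\tau$, so one of them is more than $2\tau$ from $\E\Psi$. The probability that any step is rough is thus at most $9RKM^2\eta\mu/\tau\le18cKM^2\eta/\tau$. This is at most $\delta/4$, since $\eta$ is chosen last.

Third, say that the process is \emph{alive} at $r$ if $Z_0\ge\delta/2$, all of $Z_0,\dots,Z_r$ are at least $8\tau$, and none of the first $r$ steps is rough. Put $Y_0\coloneqq\ln(1/Z_0)$ if $Z_0\ge\delta/2$, and $Y_0\coloneqq0$ otherwise. Put $Y_{r+1}\coloneqq\ln(1/Z_{r+1})$ if the process is alive at $r$ and step $r+1$ is not rough, and $Y_{r+1}\coloneqq Y_r$ otherwise.

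Condition on the pools and on $\xi_1,\dots,\xi_r$, and suppose that the process is alive at $r$. Reweight the distribution of the remaining indices by $f/Z_r$. For $r'>r$, let $\kappa_{r'}$ be the relative entropy of the resulting marginal of $\xi_{r'}$ with respect to the uniform distribution. Relative entropy with respect to a product measure is superadditive, and $f\le1$, so
\[
\sum_{r'>r}\kappa_{r'}\le\ln(1/Z_r)=Y_r.
\]
Being alive at $r$ is invariant under permutations of $P_{r+1},\dots,P_R$, because $f$ is symmetric. Taking expectations therefore gives $\E[\mathbf 1_{\text{alive}}\,\kappa_{r+1}]\le\E[Y_r]/(R-r)$.

The reweighted marginal of $\xi_{r+1}$ has density $\Lambda\coloneqq Z_{r+1}/Z_r$, which has conditional mean~$1$. If the step is not rough, then $\Lambda\ge1/2$, and in this range
\[
\Lambda-1-\ln\Lambda\le2(\Lambda\ln\Lambda-\Lambda+1).
\]
This holds because the difference of the two sides is convex on $[1/2,\infty)$ and has a double zero at~$1$. The conditional expectation of $Y_{r+1}-Y_r$ is consequently at most $2\kappa_{r+1}$. For $r<R'$ we have $R-r\ge\nu_iR$, whence
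\[
\E[Y_{R'}]\le\Bigl(1+\frac2{\nu_iR}\Bigr)^{R}\ln\frac2\delta\le e^{2/\nu_i}\ln\frac2\delta.
\]
Take $\tau\le\delta/16$. If $Z_0\ge\delta/2$, no step is rough, and $Z_{R'}<8\tau$, then $Y_{R'}>\ln(1/(8\tau))$. By Markov's inequality, this has probability at most $\delta/4$ once $\tau$ is small in terms of $\delta$ and $\nu_i$. This proves \eqref{notover} and the theorem.
\end{proof}

\end{document}
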